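\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\ii}{{\rm i}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathtt M}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}

\begin{document}
\title[Loss of almost global stability]{An Egorov inequality and loss of almost global stability for quasi-linear Hamiltonian PDEs on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every mass, small solutions of Hamiltonian Klein-Gordon equations stay small for arbitrarily long polynomial times in two known cases: on any closed manifold if the equation is semi-linear, and on spheres if it is quasi-linear. We prove that these results have no common extension. On a torus of revolution, arbitrarily close to the flat one, we exhibit a quasi-linear equation for which, for all but countably many masses, some data of size $\e$ reach size $1/\e$ in $H^\s\times H^{\s-1}$, $\s>2$, before the time $\e^{-r_0}$. The exponent $r_0$ is absolute, and the data may be small in any Sobolev or analytic norm.We also prove that the local time $\e^{-1}$ is optimal for the stability of high Sobolev norms, again for all but countably many masses. This holds on every negatively curved manifold for every non-linearity which is quasi-linear at the quadratic order, and for a model non-linearity it holds for a $C^2$-open and dense set of metrics on any closed manifold of dimension at least two.
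\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Waves on a compact manifold cannot escape to infinity, and the long time behaviour of small solutions of Hamiltonian PDEs is studied there by normal forms. For semi-linear equations the theory, developed among others in \cite{BG,BDGS,DI,BFG}, has recently reached a very general form. Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI} consider the Klein-Gordon equation on an \emph{arbitrary} closed manifold. They prove that, for almost every mass and every $r$, sufficiently smooth data of size $\e$ give solutions which exist for a time $\e^{-r}$ and remain of size $\e$ in a fixed Sobolev norm.

For quasi-linear equations, results of this strength have been obtained in special geometries. Delort treated Klein-Gordon equations on the circle \cite{De1} and on spheres \cite{De2}. Berti and Delort \cite{BD} treated gravity-capillary water waves on the circle, for even data. Feola and Iandoli \cite{FI}, by means of a non-linear Egorov theorem, treated Schr\"odinger and beam equations on the circle without any symmetry of the data, and Berti, Maspero and Murgante \cite{BMM} did the same for water waves. On flat tori of higher dimension, times longer than the local one are reached in \cite{FGI,FMM}.

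On the circle the central step is the reduction of the equation to constant coefficients. It shows that a small, time dependent perturbation of the principal symbol cannot change the frequency of a wave by more than a bounded factor. One would like to know whether the geometry is only needed for this method, that is, whether the theorem of \cite{BBGI} remains true for quasi-linear Hamiltonian equations. The purpose of this paper is to show that it does not, even if one asks only for a bound on one norm above the classical threshold of local well-posedness (Theorem \ref{thm:torus}). We also show that, for a generic metric, the stability time of high Sobolev norms can be as short as the local theory allows (Theorem \ref{thm:chaos}).

\subsection{Introduction to the Egorov inequality}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d\geq2$. Let $F(x,u,p)$ be a smooth real function of $u\in\R$ and $(x,p)\in T^*M$, with a zero of order at least three at $(u,p)=0$. For $m>0$ the Hamiltonian
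\[
H=\int_M \tfrac12\big(u_t^2+|\nabla u|^2+mu^2\big)+F(x,u,du)
\]
generates the equation
\begin{equation}\label{KG}
u_{tt}-\Delta u+mu={\rm div}\big(\pa_pF(x,u,du)\big)-\pa_uF(x,u,du).
\end{equation}
We write $U=(u,u_t)$ and denote by $|\cdot|_\s$ the norm of $\HH^\s:=H^\s\times H^{\s-1}$. Each of the almost global results for Klein-Gordon equations quoted above implies, for almost every $m$, the following weak statement.

\medskip
\noindent{\bf (AG)} \emph{For every $r$ there are $s\geq\s>d/2+1$ such that, for $\e$ small, all data with $|U(0)|_s\leq\e$ give solutions which exist on $[0,\e^{-r}]$ and satisfy $|U(t)|_\s\leq1$.}
\medskip

A perturbation $\psi$ of a solution of size $\e$ solves, at first order, an equation $\psi_{tt}+A(t)\psi=0$. The principal symbol of $A$ is $h^2$, with $h(t,x,\xi)=|\xi|(1+O(\e))$. High frequencies travel along the \emph{rays}, the trajectories of the Hamiltonian $h$, and conserve approximately the $\HH^{1/2}$ norm. Since $h$ depends on time, $|\xi|$ may vary along a ray. If it is multiplied by $K$, the $\HH^\s$ norm of the wave is multiplied by $K^{\s-1/2}$.

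Egorov's theorem makes this precise for bounded times. Our abstract result, Theorem \ref{thm:ego}, is a one-sided version with no restriction on the time. Suppose that a bounded symbol does not decrease along the rays and is supported in $|\xi|\geq\lambda(t)$, where $1/\lambda$ has a small integral. Then a fixed part of the $\HH^{1/2}$ norm of some solution stays above the frequency $\lambda(t)$. The problem is thus reduced to finding rays with exponentially growing frequency, although the mass is not resonant.

\subsection{Ideas of the proof}
Consider the toy model $h=(1+\e\cos(x-\omega t))\xi$ on the circle, with $\xi>0$. The phase $\vartheta=x-\omega t$ satisfies
\[
\dot\vartheta=1-\omega+\e\cos\vartheta,\qquad \dot\xi=\e\xi\sin\vartheta .
\]
If $|1-\omega|<\e$, the phase has an attracting equilibrium, at which $\xi$ grows exponentially. In the same way a closed geodesic of length $L$ can be accelerated by a wave of frequency $\omega$ with $\omega L\in2\pi\Z$. For a given geodesic, a typical mass excludes this resonance. We restore it in two ways.

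The first uses \emph{long} closed geodesics. The frequency of a non-linear oscillation of amplitude $a$ differs from the linear one by a quantity of order $a^2$. Hence, if $L\gtrsim\e^{-2}$, the resonance holds for some $a\in[\e,2\e]$, whatever the mass. We need such a geodesic to be coupled to the oscillation with a strength which is only polynomially small, and to be stable. This happens on a torus of revolution whose shortest parallel is degenerate. The geodesics which linger near that parallel cross the rest of the torus in a bounded time, and there they receive one kick per turn. We obtain a periodic ray which attracts its neighbours and whose frequency grows at the rate $\e^{14}$.

The second uses a \emph{homoclinic} geodesic. A ray can wait near a hyperbolic closed geodesic until the phase of the wave is favourable, make one excursion, and start again. This gives growth at the rate $\e$. Such rays are unstable, so they can be followed only by waves of very high initial frequency. For this reason Theorem \ref{thm:chaos} concerns only the norm in which the data are small.

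Several ingredients have a long history. The attracting phase is the phase stability of particle accelerators \cite{McM}. Exponential growth of linear waves along periodic rays appears in \cite{Coo,CR}. Positive commutators are used to produce growth of Sobolev norms in \cite{Ma} and, for quasi-linear equations on the circle, in \cite{MMu,LMMT}. The gain of energy along homoclinic geodesics goes back to Mather; see \cite{BT,DLS,GT}. Our contribution is to make these mechanisms work, in polynomial time, near the zero solution of an autonomous Hamiltonian PDE with non-resonant mass.

\subsection{Applications to quasi-linear PDEs}

\noindent{\bf A torus of revolution.} Let $\eta>0$ be arbitrary and consider on $\T^2=(\R/2\pi\Z)^2$ the metric
\begin{equation}\label{metric}
g=\rho(y)(dx^2+dy^2),\qquad \rho(y)=1+\eta\sin^4(y/2).
\end{equation}
For $F=\frac14u^4+\frac12\chi u^{12}|p|^2$, with $\chi\in C^\infty(\T^2;\R)$, equation \eqref{KG} reads
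\begin{equation}\label{KGtorus}
u_{tt}-\Delta u+mu+u^3={\rm div}(\chi u^{12}\nabla u)-6\chi u^{11}|\nabla u|^2 .
\end{equation}

\begin{theorem}{\bf (Loss of almost global stability).}\label{thm:torus}
There are a function $\chi$, a countable set $\mathcal N\subset(0,\infty)$ and an absolute constant $r_0$ such that the following holds for every $m\in(0,\infty)\setminus\mathcal N$ and every $\s>2$.

\noindent$(i)$ Let $s\geq\s$. For every small $\e>0$ there is a smooth real solution of \eqref{KGtorus} on an interval $[0,t_*]$ such that
\[
|U(0)|_s\leq\e,\qquad |U(t_*)|_\s\geq\e^{-1},\qquad t_*\leq C\e^{-14}\log(1/\e),
\]
where $C$ does not depend on $\e$.

\noindent$(ii)$ Let $\varrho>0$. For every small $\e>0$ there is a smooth real solution such that
\[
\sum_{k\in\Z^2}e^{\varrho|k|}|\widehat{U(0)}(k)|\leq\e,\qquad |U(t_*)|_\s\geq\e^{-1},\qquad t_*\leq\e^{-r_0}.
\]
In both cases $U(0)$ is a pair of trigonometric polynomials.
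\end{theorem}

Thus (AG) fails with $r=15$. If the right hand side of \eqref{KGtorus} is removed, (AG) holds on the same surface by \cite{BBGI}. Taking the product with any closed manifold, and solutions which do not depend on the new variables, one obtains counterexamples in every dimension $d\geq2$.

\medskip
\noindent{\bf Manifolds with a homoclinic geodesic.} Let $F_3$ be the cubic part of $F$ in $(u,p)$. We consider the following hypothesis.

\medskip
\noindent{\bf (H)} \emph{The geodesic flow on $S^*M$ has a hyperbolic closed orbit with a transverse homoclinic orbit. The latter contains a point $(x_*,\xi_*)$ such that $x_*$ is not on the closed geodesic and the linear form $(u,p)\mapsto\pa_p^2F_3(x_*,u,p)(\xi_*,\xi_*)$ is not zero.}
\medskip

\begin{theorem}{\bf (Optimality of the local time).}\label{thm:chaos}
Assume {\rm (H)}. For every $m>0$ outside a countable set and every $s\geq d+5$ there is $C>0$ with the following property. For every $K\geq2$ and every $\e\leq\e_0(K)$ there is a smooth real solution of \eqref{KG} on an interval $[0,t_*]$ such that
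\[
|U(0)|_s\leq\e,\qquad |U(t_*)|_s\geq K\e,\qquad t_*\leq C\e^{-1}\log K .
\]
\end{theorem}

Some comments are in order.
\begin{itemize}
\item The usual energy inequality shows that such a growth needs a time at least $c\,\e^{-1}\log K$ for large $K$. For semi-linear equations, instead, the local time can be improved on every manifold \cite{DI}.
\item If the geodesic flow is Anosov, for instance if the curvature is negative, the orbits homoclinic to a closed orbit are transverse and dense \cite{KH}. Hence (H) holds as soon as $\pa_p^2F_3\not\equiv0$.
\item For $F_3=u|p|^2$, (H) only asks for a transverse homoclinic orbit. By a theorem of Contreras \cite{Con}, this holds for a $C^2$-open and dense set of smooth metrics on any $M$.
\item We prove growth of norms, not the formation of a singularity. Whether the solutions of Theorem \ref{thm:torus} eventually blow up, and whether (AG) fails on negatively curved manifolds, is left open. The exponents $12$ and $14$ have not been optimized.
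\end{itemize}

\subsection{Plan of the paper}
Section \ref{sec:calc} collects the tools. In Section \ref{sec:main} we state the abstract results and deduce Theorems \ref{thm:torus} and \ref{thm:chaos}. In Section \ref{sec:conj} we prove the Egorov inequality and a normal form for the linearized equation. The accelerated rays are constructed in Sections \ref{sec:torus} and \ref{sec:homo}.

\section{Pseudo-differential calculus}\label{sec:calc}

\subsection{Classes of operators}
We denote by $\|\cdot\|_\s$ the norm of $H^\s(M)$, by $(\cdot,\cdot)$ the $L^2$ product and by $|\xi|$ the Riemannian norm. We write $A\lesssim B$ for $A\leq CB$, and $A\asymp B$ if also $B\lesssim A$.

Let $S^\mu=S^\mu_{1,0}(T^*M)$, let $\Op$ be a fixed quantization and let $OPS^\mu$ be the corresponding class of operators. The subclass of classical operators is $\Psi^\mu$. We use the standard calculus \cite{Ho3,Tay}, each estimate of which involves finitely many semi-norms.

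An operator $P$ is \emph{symmetric} if it equals its transpose $P^T$ for the bilinear form $\int uv$. Its principal symbol is then even in $\xi$. Moreover $P=\Re P+\ii\,\Im P$, where $\Re P$ and $\Im P$ are real and self-adjoint. We fix a real, positive, self-adjoint $\Lambda\in\Psi^1$ with principal symbol $|\xi|$. In the applications $\Lambda^2$ is $-\Delta+m$, up to a smoothing operator of finite rank.

\begin{proposition}[{\cite[Thm. 18.1.14]{Ho3}, \cite[Ch. XII]{Tay}}]\label{prop:calc}
$(i)$ If $0\leq k\in S^0$, then $\Re(\Op(k)\varphi,\varphi)\geq-C\|\varphi\|_{-1/2}^2$, where $C$ is bounded by a fixed semi-norm of $k$.

\noindent$(ii)$ If $f$ ranges in a bounded subset of $S^0(\R)$ and vanishes on $(-\infty,1/2]$, then $f(\Lambda)-\Op(f(|\xi|))$ ranges in a bounded subset of $OPS^{-1}$.
\end{proposition}

We consider families $R(t)$ which depend on a small parameter $\e$. We write $R=O(\epsilon)$ in $\Psi^\mu$ if each semi-norm of each $\pa_t^jR$ is at most $C\epsilon$ for $\e$ small, with $C$ independent of $\e$ and $t$.

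\begin{definition}{\bf (Admissible families).}\label{def:adm}
A family $A(t)$ of real symmetric operators is \emph{admissible} if $A-\Lambda^2=O(\e)$ in $\Psi^2$. We denote by $h>0$ the square root of its principal symbol, and by
\[
\mathrm Db=\pa_tb+\pa_\xi h\cdot\pa_xb-\pa_xh\cdot\pa_\xi b
\]
the derivative along the rays. The \emph{propagator} of $A$ is the solution operator of
\begin{equation}\label{lin}
\psi_{tt}+A(t)\psi=0
\end{equation}
between two times, acting on the real pairs $\Psi=(\psi,\psi_t)\in\HH^{1/2}$.
\end{definition}

\begin{definition}{\bf (Escape functions).}
Let $\lambda(t)\geq1$ be continuous. A smooth function $b(t,x,\xi)$ is an \emph{escape function above $\lambda$} if
\[
0\leq b\leq1,\qquad \mathrm Db\geq0,\qquad b=0\ \text{ for }|\xi|\leq\lambda(t).
\]
It has \emph{size} $\MM\geq1$ if, for all $t$, the $S^0$ semi-norms of $b$ and $\pa_tb$ of order at most $n_0$ are bounded by $\MM$. Here $n_0$ is a large integer depending only on $d$.
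\end{definition}

\subsection{The Cauchy problem}
We use the following classical result \cite{HKM,Ho}.

\begin{proposition}\label{prop:cauchy}
Smooth data at which \eqref{KG} is hyperbolic give a unique smooth local solution. It can be continued as long as the equation stays uniformly hyperbolic and $|U|_\s$ stays bounded. Here $\s>d/2+2$ in general, and $\s>d/2+1$ for equation \eqref{KGtorus}, whose principal coefficients do not depend on $\nabla u$.
\end{proposition}

\section{Main results and applications to PDEs}\label{sec:main}

\subsection{The linearized equation}
The first two statements are proved in Section \ref{sec:conj}.

\begin{theorem}{\bf (Egorov inequality).}\label{thm:ego}
Let $A(t)$, $t\in[0,T]$, be admissible, and let $\Gamma\geq1$ bound the norm of its propagator. Let $b$ be an escape function above $\lambda$, of size $\MM$, with $b(0,x_0,\xi_0)=1$. There is $c_0>0$ such that, if $\e$ is small and
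\begin{equation}\label{small}
\MM|\xi_0|^{-1/2}+\MM\,\Gamma^2\Big(\frac1{\lambda(T)}+\int_0^T\frac{dt}{\lambda(t)}\Big)\leq c_0,
\end{equation}
then \eqref{lin} has a smooth real solution with
\begin{gather}
|\Psi(0)|_{1/2}\leq1,\qquad |\Psi(0)|_\s\leq C_\s|\xi_0|^{\s-1/2}\quad(\s\geq0),\label{data}\\
|\Psi(T)-W|_{1/2}+\lambda(T)^{1/2-\s}|W|_\s\geq c_\s\qquad\text{for all }W\in\HH^\s\quad(\s\geq1/2).\label{high}
\end{gather}
The positive constants $c_0,c_\s,C_\s$ do not depend on $\e,T,\Gamma,b,\lambda$. The smallness of $\e$ may depend on $\s$.
\end{theorem}

\begin{proposition}{\bf (Normal form).}\label{prop:nf}
$(i)$ The propagator of an admissible family between the times $t,t'$ has norm at most $Ce^{C\e|t-t'|}$.

\noindent$(ii)$ Let $A(t)=\mathcal A(\omega(a)t,a)$ with $0<a\leq2\e$. Assume that $\omega$ is smooth and that $\mathcal A(\vartheta,a)$ is a smooth family of real symmetric operators in $\Psi^2$, $2\pi$-periodic in $\vartheta$, with $\mathcal A(\vartheta,0)=\Lambda^2$. Assume that its Taylor coefficients at $a=0$ are trigonometric polynomials in $\vartheta$, and that no sum of two eigenvalues of $\Lambda$ belongs to $\omega(0)\Z$. Then, for every $r$, the propagator is bounded uniformly in $\e$ for $|t-t'|\leq\e^{-r}$.
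\end{proposition}

Let $\bar u$ be a smooth solution of \eqref{KG} on $[0,T]$ and let $A(t)$ be the linearized operator. Then $\bar u+w$ is a solution if and only if $w_{tt}+A(t)w=\mathcal R(t,w)$, with $\mathcal R$ at least quadratic in $w$. We write $W=(w,w_t)$ and take $\s$ as in Proposition \ref{prop:cauchy}.

\begin{lemma}{\bf (Non-linear comparison).}\label{lem:nl}
Let $\Gamma\geq1$ bound the propagator of $A$ on $[0,T]$, and let $R,\delta,\theta>0$. Assume that, whenever $\|w\|_\s\leq R$ and $\|w\|_{1/2}\leq3\Gamma\delta$, the equation is uniformly hyperbolic at $\bar u+w$ and
\[
\|\mathcal R(t,w)\|_{-1/2}\leq C_1\|w\|_{1/2}^{1+\theta}.
\]
Assume also that $\iota:=C_1T\,\Gamma(3\Gamma)^{1+\theta}\delta^\theta<1$. Let $\Psi$ be a smooth solution of \eqref{lin} with $|\Psi(0)|_{1/2}\leq2$ and $\delta|\Psi(0)|_\s<R$. Then the solution with $W(0)=\delta\Psi(0)$ satisfies one of the following:

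\noindent$(a)$ it is smooth on $[0,t_*]$ for some $t_*\leq T$, and $|W(t_*)|_\s=R$;

\noindent$(b)$ it is smooth on $[0,T]$, $|W(T)|_\s\leq R$ and $|\delta^{-1}W(T)-\Psi(T)|_{1/2}\leq\iota$.
\end{lemma}

\begin{proof}
As long as $|W|_\s<R$ and $|W|_{1/2}\leq3\Gamma\delta$, Duhamel's formula gives $|W-\delta\Psi|_{1/2}\leq\iota\delta$. Hence $|W|_{1/2}<3\Gamma\delta$. We conclude by continuity and Proposition \ref{prop:cauchy}.
\end{proof}

\subsection{Accelerated rays}
Let $u_a(t)$ solve $u''+mu+u^3=0$ with datum $(a,0)$. It is a solution of \eqref{KGtorus} for every $\chi$. It has the form
\begin{equation}\label{duff}
u_a(t)=af(\omega(a)t,a),\qquad f(\vartheta,0)=\cos\vartheta,\qquad \omega(a)=\sqrt m+\frac{3a^2}{8\sqrt m}+O(a^4),
\end{equation}
with $f,\omega$ smooth and $f$ $2\pi$-periodic in $\vartheta$. Expanding $\omega^2\pa_\vartheta^2f+mf+a^2f^3=0$ in powers of $a$, one sees by induction that the Taylor coefficients of $f$ are trigonometric polynomials. The linearized operator at $u_a$ is
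\begin{equation}\label{Aa}
A(t)=-{\rm div}\big((1+\chi u_a^{12})\nabla\big)+m+3u_a^2 .
\end{equation}

\begin{proposition}{\bf (An attracting ray).}\label{prop:sink}
There are a function $\chi$ and an absolute constant $N$ such that, for every $m>0$ and every small $\e$, there are $a\in[\e,2\e]$ and $\kappa\asymp\e^{14}$ with the following property. For every $\lambda_0\geq1$ the operator \eqref{Aa} has an escape function $b$ above $\lambda(t)=\lambda_0e^{\kappa t}$, $t\geq0$. Its size is $\e^{-N}$, and $b(0,\cdot)=1$ at some point whose frequency is comparable to $\lambda_0$.
\end{proposition}

In the setting of (H), we associate to a real function $e$ on $M$ the symbol
\begin{equation}\label{ve}
v_e(x,\xi)=\frac{\pa_p^2F_3(x,e(x),de(x))(\xi,\xi)}{2|\xi|^2}.
\end{equation}

\begin{proposition}{\bf (A ray with homoclinic excursions).}\label{prop:homo}
Assume {\rm (H)}. There is a real eigenfunction $e$, with $-\Delta e=\mu e$, such that for all but countably many $m>0$ there is $\gamma>0$ with the following property. Let $\omega=\sqrt{m+\mu}$ and $\tau>0$. Let $h$ be smooth and positively homogeneous of degree one in $\xi$, and suppose that
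\begin{equation}\label{hexp}
h=|\xi|\big(1+\e v_e\cos\omega t+O(\e^2)\big)\quad\text{in }C^2\big([0,2\tau/\e]\times S^*M\big).
\end{equation}
Then, for $\e$ small, some ray satisfies $|\xi(\tau/\e)|\geq\frac12e^{\gamma\tau}|\xi(0)|$.
\end{proposition}

These two propositions are proved in Sections \ref{sec:torus} and \ref{sec:homo}.

\subsection{Applications}

\begin{proof}[{\bf Proof of Theorem \ref{thm:torus}}]
We take $\chi,N,a,\kappa$ from Proposition \ref{prop:sink} and set $r_0=4N+46$. It is enough to find data of size $O(\e)$, since $\e$ can then be divided by a constant.

\smallskip
\noindent{\bf Linear bounds.} Let $0<\mu_1\leq\mu_2\leq\dots$ be the non-zero eigenvalues of $-\Delta$. Let $\mathcal N$ be the set of the $m$ such that
\[
\sqrt{m+\mu_j}+\sqrt{m+\mu_k}\in\sqrt m\,\Z\qquad\text{for some }j,k\geq1 .
\]
The left hand side divided by $\sqrt m$ is strictly decreasing in $m$, so $\mathcal N$ is countable.

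The operator \eqref{Aa} commutes with the orthogonal projector $\Pi_0$ on the constants. Set $\widetilde A=A+\mu_1\Pi_0$ and $\Lambda^2=-\Delta+m+\mu_1\Pi_0$. For $m\notin\mathcal N$, Proposition \ref{prop:nf}$(ii)$ shows that the propagator of $\widetilde A$ is bounded by a constant on $[0,\e^{-r_0}]$.

On functions with zero mean we have $A=\widetilde A$. On the constants, \eqref{lin} is a Hill equation with the periodic solution $u_a'$. Its monodromy matrix is therefore unipotent, and it is bounded uniformly in $a$. Hence the propagator of $A$ on $[0,T]$, $T\leq\e^{-r_0}$, is bounded by some $\Gamma\lesssim1+T$.

\smallskip
\noindent{\bf The datum.} Set $\lambda_0=\e^{-2N-15}$. In case $(i)$ let $\delta=\e^n$, with $n$ large depending on $s$ and $\s$. In case $(ii)$ let $\delta=\exp(-\lambda_0^2/\e)$. Define
\[
T=\kappa^{-1}\log(1/\delta),\qquad\text{so that}\qquad\lambda(T)\geq1/\delta .
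\]
Then $T\lesssim\e^{-14}\log(1/\e)$ in case $(i)$, and $T\lesssim\e^{-4N-45}$ in case $(ii)$.

Since $\int_0^\infty dt/\lambda=1/(\kappa\lambda_0)$, condition \eqref{small} holds for $\widetilde A$. Let $\Psi$ be the solution given by Theorem \ref{thm:ego}. Let $\Psi^\flat(0)$ be obtained from $\Psi(0)$ by keeping the Fourier modes $|k|\leq\lambda_0^2$ and then subtracting the mean. By \eqref{data} with the exponents $1$ and $0$,
\[
|\Psi^\flat(0)-\Psi(0)|_{1/2}\lesssim\lambda_0^{-1/2}.
\]
The solution $\Psi^\flat$ with this datum is the same for $A$ and for $\widetilde A$. Hence $|\Psi^\flat(T)-\Psi(T)|_{1/2}\lesssim\lambda_0^{-1/2}$.

We take $U(0)=(a,0)+\delta\Psi^\flat(0)$. By the choice of $\delta$, it has size $O(\e)$ in the required norm.

\smallskip
\noindent{\bf The non-linear terms.} Since $\nabla u_a=0$, we have
\[
\mathcal R(t,w)={\rm div}\big(\chi((u_a+w)^{12}-u_a^{12})\nabla w\big)-6\chi(u_a+w)^{11}|\nabla w|^2-w^2(3u_a+w).
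\]
Fix $0<\varsigma<\min(1/2,\s-2)$. In dimension two, $H^{1+\varsigma}$ is an algebra which acts on $H^{1/2}$ by multiplication. Moreover $L^{4/3}\subset H^{-1/2}$ and $H^{1/4}\subset L^{8/3}$. Hence, if $\|w\|_{1+\varsigma}\leq1$, interpolation gives
\[
\|\mathcal R(t,w)\|_{-1/2}\lesssim\|w\|_{1+\varsigma}\|w\|_{3/2}+\|w\|_{5/4}^2\lesssim\|w\|_{1/2}^{1+\theta}\|w\|_\s^{1-\theta},
\qquad\theta=1-\frac{3/2+\varsigma}{\s-1/2}>0 .
\]
Take $R=2/\e$. The quantities $R,\Gamma,T$ are bounded by fixed powers of $1/\e$, while $\delta$ is smaller than a power of $\e$ as high as we wish. By interpolation, $\|w\|_\s\leq R$ and $\|w\|_{1/2}\leq3\Gamma\delta$ then imply $\|w\|_{1+\varsigma}\leq\e$. So Lemma \ref{lem:nl} applies to $\Psi^\flat$, with $\iota\to0$ as $\e\to0$.

In case $(b)$ of the lemma, \eqref{high} applied to $\delta^{-1}W(T)$ gives
\[
c_\s\leq\iota+C\lambda_0^{-1/2}+2\e^{-1}\delta^{\s-3/2}.
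\]
This is false for $\e$ small. Hence $(a)$ holds, and $|U(t_*)|_\s\geq2/\e-C\e\geq1/\e$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:chaos}}]
Take $e,\omega,\gamma$ from Proposition \ref{prop:homo}, and let $\Lambda^2=-\Delta+m$. We also discard the countably many $m$ for which $4\omega^2=4(m+\mu)$ is an eigenvalue of $\Lambda^2$.

\smallskip
\noindent{\bf The background solution.} Let $\mathcal Q$ be the quadratic part of the right hand side of \eqref{KG}. The function
\[
u^{\rm app}=\e e\cos\omega t+\frac{\e^2}2\Big(\Lambda^{-2}\mathcal Q(e)+\cos(2\omega t)\,(\Lambda^2-4\omega^2)^{-1}\mathcal Q(e)\Big)
\]
solves \eqref{KG} up to an error $O(\e^3)$ in every $H^k$. Let $\bar u$ be the solution with the same Cauchy data. As long as $\bar u-u^{\rm app}$ is $O(\e)$, it solves a wave equation whose coefficients differ from the free ones by $O(\e)$. The energy inequality then bounds its $\HH^k$ norm by $C_k\e^3te^{C_k\e t}$.

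Fix $\tau\geq1$ and let $T=\tau/\e$. For $\e$ small, depending on $\tau$ and $k$, the solution $\bar u$ exists on $[0,2T]$ and $\bar u=\e e\cos\omega t+O_\tau(\e^2)$ in $H^k$. By the equation, the same holds for its time derivatives. Thus the linearized operator $A(t)$ is admissible, with constants independent of $\tau$. Its principal symbol is
\[
h^2=|\xi|^2+\pa_p^2F(x,\bar u,d\bar u)(\xi,\xi),
\]
so \eqref{hexp} holds. From now on $\tau$ and $\e$ are fixed. Proposition \ref{prop:nf}$(i)$ provides a bound $\Gamma$ for the propagator.

\smallskip
\noindent{\bf The escape function.} Consider the ray of Proposition \ref{prop:homo}, with $|\xi(0)|=1$. Let $0\leq b^\flat\leq1$ be smooth, homogeneous of degree zero and equal to $1$ at its initial point. Choose its support so small that every ray issued from it multiplies $|\xi|$ by at least $e^{\gamma\tau}/4$ in the time $T$.

Let $\Theta$ be a smooth non-decreasing function, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Define $b$ by
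\[
\mathrm Db=0,\qquad b(0)=\Theta(|\xi|/\lambda_0)\,b^\flat .
\]
By homogeneity of the flow, $b$ has a size independent of $\lambda_0$. It is an escape function above a function $\lambda(t)$ which is proportional to $\lambda_0$ and satisfies $\lambda(T)\geq e^{\gamma\tau}\lambda_0/8$. For $\lambda_0$ large, Theorem \ref{thm:ego} applies with $|\xi_0|=\lambda_0$ and gives a solution $\Psi$.

\smallskip
\noindent{\bf Conclusion.} Set
\[
\delta=\e\lambda_0^{1/2-s},\qquad R=\tfrac12c_s(e^{\gamma\tau}/8)^{s-1/2}\e .
\]
Then $\delta|\Psi(0)|_s\leq C_s\e<R$ if $\tau$ is large. For $w$ small in $C^2$, the Sobolev embedding and interpolation give
\[
\|\mathcal R(t,w)\|_0\lesssim\|w\|_{(d+5)/2}^2\lesssim\|w\|_{1/2}^{1+\theta}\|w\|_s^{1-\theta},
\]
where $\theta>0$ because $s\geq d+5$. So Lemma \ref{lem:nl} applies with $\s=s$, and $\iota\to0$ as $\lambda_0\to\infty$.

In case $(b)$, \eqref{high} would give $c_s\leq\iota+c_s/2$, which is false for large $\lambda_0$. Hence $(a)$ holds. The solution $u=\bar u+w$ satisfies $|U(0)|_s\leq C\e$ and $|U(t_*)|_s\geq R-C\e$, with $C$ independent of $\tau$. It remains to take $\tau=C'\log K$, with $C'$ large, and to rename $C\e$ as $\e$.
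\end{proof}

\section{Conjugations}\label{sec:conj}

\subsection{Diagonalization of the linearized equation}
We reduce \eqref{lin} to a scalar equation of first order by the classical factorization of second order operators \cite{Tay}. This plays the role of the block-diagonalization of \cite{FI}. For a symmetric family $P(t)\in\Psi^1$ set
\[
E(P)=P^2-\ii\pa_tP-A .
\]
If $\psi$ solves \eqref{lin}, a direct computation shows that
\begin{equation}\label{phi}
\varphi=P\psi+\ii\psi_t\qquad\text{solves}\qquad\varphi_t=-\ii P\varphi+\ii E(P)\psi .
\end{equation}

\begin{lemma}\label{lem:ric}
Let $A$ be admissible and $\epsilon\leq\e$. Let $P_0$ be symmetric, with $P_0-\Lambda=O(\e)$ in $\Psi^1$ and $E(P_0)=O(\epsilon)$ in $\Psi^2$. Then there is a symmetric $P$, with principal symbol $h$, such that $P-\Lambda=O(\e)$ in $\Psi^1$ and $E(P)=O(\epsilon)$ in $\Psi^0$.
\end{lemma}

\begin{proof}
For an even homogeneous symbol $q$, cut off near $\xi=0$, set ${\rm Sym}(q)=\frac12(\Op(q)+\Op(q)^T)$. Its principal symbol is $q$.

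Let $p_0$ be the principal symbol of $P_0$. That of $E(P_0)$ is $p_0^2-h^2$, so $h-p_0=O(\epsilon)$. Let $P_1=P_0+{\rm Sym}(h-p_0)$. Then $E(P_1)$ is $O(\epsilon)$ in $\Psi^2$ and its symbol of order two vanishes. Thus it is $O(\epsilon)$ in $\Psi^1$. Its symbol $e_1$ of order one is even, and $P=P_1-{\rm Sym}(e_1/2h)$ has the required properties.
\end{proof}

For such a $P$ write $P=P_r+\ii Q$ with $P_r,Q$ real, and let $E=E(P)$. Then $Q\in\Psi^0$, and $P_r$ is positive and invertible for $\e$ small. Since $\Re\varphi=P_r\psi$ and $\Im\varphi=Q\psi+\psi_t$, the map $\Psi\mapsto\varphi$ is a real isomorphism, and
\begin{equation}\label{equiv}
\|\varphi\|_{\s-1}\asymp|\Psi|_\s,\qquad(P_r^{-1}\varphi,\varphi)\asymp|\Psi|_{1/2}^2 .
\end{equation}
Taking the imaginary part of $E$, we find
\begin{equation}\label{imE}
P_rQ+QP_r-\pa_tP_r=\Im E .
\end{equation}
In particular the principal symbol of $Q$ is $\pa_th/2h$. Finally, \eqref{phi} gives, for a self-adjoint family $K(t)$,
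\begin{equation}\label{heis}
\frac d{dt}(K\varphi,\varphi)=\big((\pa_tK+\ii[P_r,K]+QK+KQ)\varphi,\varphi\big)+2\Re(\ii KE\psi,\varphi).
\end{equation}

\subsection{Proof of Proposition \ref{prop:nf}}
Let $P$ be as in Lemma \ref{lem:ric} and take $K=P_r^{-1}$ in \eqref{heis}. By \eqref{imE}, the operator in the first term is $P_r^{-1}(\Im E)P_r^{-1}$. Hence the right hand side is $O(\epsilon)|\Psi|_{1/2}^2$. By \eqref{equiv} and Gronwall's lemma, the propagator is bounded by $Ce^{C\epsilon|t-t'|}$. The choice $P_0=\Lambda$, $\epsilon=\e$ proves $(i)$.

For $(ii)$ we may take $r$ to be a positive integer, and it suffices to find $P_0$ with $\epsilon=\e^r$. We look for
\[
P_0=\Lambda+\sum_{1\leq k<r}a^kX_k(\omega(a)t),
\]
where the $X_k(\vartheta)$ are trigonometric polynomials with symmetric coefficients in $\Psi^1$. The terms of degree $k$ in $a$ of $E(P_0)$ vanish if
\[
\Lambda X_k+X_k\Lambda-\ii\omega(0)\pa_\vartheta X_k=G_k .
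\]
Here $G_k$ is a trigonometric polynomial with symmetric coefficients in $\Psi^2$, determined by $X_1,\dots,X_{k-1}$. So we have to solve finitely many homological equations
\begin{equation}\label{homol}
\Lambda X+X\Lambda+n\omega(0)X=G,\qquad n\in\Z,\quad G=G^T\in\Psi^2 .
\end{equation}

If $G\in\Psi^\mu$, the operator $\frac12\Lambda^{-1}G$ solves \eqref{homol} up to an error in $\Psi^{\mu-1}$. By iteration and asymptotic summation we are reduced to a smoothing $G$. In a real basis of eigenfunctions of $\Lambda$, with eigenvalues $\omega_j$, the equation reads
\[
(\omega_j+\omega_k+n\omega(0))X_{jk}=G_{jk}.
\]
The divisors do not vanish and tend to infinity with $j+k$. Hence they are bounded away from zero, and $X$ is smoothing. The same formula shows that the solution of \eqref{homol} is unique, and therefore symmetric. Taylor's formula now gives $E(P_0)=O(a^r)$ in $\Psi^2$. \qed

\subsection{Proof of Theorem \ref{thm:ego}}
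Let $P$ be given by Lemma \ref{lem:ric} with $P_0=\Lambda$ and $\epsilon=\e$. Set
\[
k=b/h,\qquad K=\tfrac12\big(\Op(k)+\Op(k)^*\big).
\]
Since $b$ vanishes for $|\xi|\leq\lambda(t)$, the symbols $\lambda(t)k$ and $\lambda(t)\pa_tk$ have semi-norms $O(\MM)$ in $S^0$.

\smallskip
\noindent{\bf Almost monotonicity.} Since $\mathrm Dh=\pa_th$, the principal symbol of the first operator in \eqref{heis} is
\[
\mathrm Dk+\frac{\pa_th}{h}\,k=\frac{\mathrm Db}{h}\geq0 .
\]
The remainder is $O(\MM/\lambda(t))$ in $OPS^{-1}$. We apply Proposition \ref{prop:calc}$(i)$ to $\lambda(t)\mathrm Db/h$. The last term of \eqref{heis} is $O(\MM/\lambda(t))\|\psi\|_{1/2}\|\varphi\|_{-1/2}$. So, for every solution with $|\Psi(0)|_{1/2}\leq1$,
\begin{equation}\label{mono}
(K\varphi,\varphi)(T)\geq(K\varphi,\varphi)(0)-C\MM\,\Gamma^2\int_0^T\frac{dt}{\lambda(t)} .
\end{equation}

\noindent{\bf The initial time.} In a chart around $x_0$ take the coherent state
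\[
\varphi(0)=c\,|\xi_0|^{(d+2)/4}e^{\ii\xi_0\cdot(x-x_0)}\phi\big(|\xi_0|^{1/2}(x-x_0)\big),\qquad0\neq\phi\in C_c^\infty(\R^d).
\]
Then $\|\varphi(0)\|_0^2\asymp|\xi_0|$ and $\|\varphi(0)\|_{\s-1}\lesssim|\xi_0|^{\s-1/2}$ for $\s\geq0$. By \eqref{equiv} we get \eqref{data}, if $c$ is a small constant.

This state is concentrated at distance $|\xi_0|^{-1/2}$ from $x_0$ and $|\xi_0|^{1/2}$ from $\xi_0$. Hence
\[
\|(\Op(k)-k(0,x_0,\xi_0))\varphi(0)\|_0\lesssim\MM|\xi_0|^{-3/2}\|\varphi(0)\|_0 .
\]
Since $k(0,x_0,\xi_0)\geq1/(2|\xi_0|)$, there is $c_1>0$ such that
\begin{equation}\label{init}
(K\varphi,\varphi)(0)\geq c_1-C\MM|\xi_0|^{-1/2}.
\end{equation}

\noindent{\bf The final time.} Let $\lambda=\lambda(T)$. Let $\Theta$ be smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. The symbol
\[
\lambda\big(2|\xi|^{-1}\Theta(|\xi|/\lambda)^2-k(T)\big)
\]
is non-negative and is $O(\MM)$ in $S^0$. By both items of Proposition \ref{prop:calc},
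\begin{equation}\label{fin}
(K\varphi,\varphi)(T)\leq C\|\Theta(\Lambda/\lambda)\varphi(T)\|_{-1/2}^2+C\MM\,\Gamma^2/\lambda .
\end{equation}
If $c_0$ is small, \eqref{small} and \eqref{mono}--\eqref{fin} give $\|\Theta(\Lambda/\lambda)\varphi(T)\|_{-1/2}\geq c_2>0$.

Finally, write $\Psi(T)=W+(\Psi(T)-W)$ and split $\varphi(T)$ accordingly. By \eqref{equiv}, the two parts contribute at most $C\lambda^{1/2-\s}|W|_\s$ and $C|\Psi(T)-W|_{1/2}$ to this norm. This proves \eqref{high}. \qed

\section{Rays on the torus of revolution}\label{sec:torus}
In this section we prove Proposition \ref{prop:sink}. Constants may depend on $m$ and $\eta$, while the exponents $N_1,N_2,N$ are absolute.

\subsection{The return map}
Let $(\xi,\zeta)$ be dual to $(x,y)$. For the operator \eqref{Aa} we have $h^2=(\xi^2+\zeta^2)/n$, with $n=\rho/(1+\chi u_a^{12})$. In the region $\zeta>0$ set
\[
\nu=\xi/h,\qquad\ell=\log h,\qquad S(y,x,t,\nu)=\sqrt{n-\nu^2}=\zeta/h .
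\]
Along a ray $\dot x=\nu/n$, $\dot y=S/n$, $\dot h=-hn_t/2n$ and $\dot\xi=hn_x/2n$. Taking $y$ as the independent variable, we obtain
\begin{equation}\label{contact}
\frac{d}{dy}(x,t,\nu)=Y_S:=\big(-S_\nu,\ S-\nu S_\nu,\ S_x+\nu S_t\big),\qquad\frac{d\ell}{dy}=-S_t .
\end{equation}
For the contact form $\alpha=dt-\nu\,dx$ one checks that $\alpha(Y_S)=S$ and $\mathcal L_{Y_S}\alpha=S_t\alpha$. Thus $Y_S$ is the contact field with Hamiltonian $S$, and the flow preserves $e^\ell\alpha$.

For $a=0$ we have $S=S_0=\sqrt{\rho-\nu^2}$. The flow from the height $\pi$ to the height $y$ is then $\Phi_y(x,t,\nu)=(x+x_y(\nu),t+t_y(\nu),\nu)$, where
\[
x_y(\nu)=\int_\pi^y\frac{\nu\,dy'}{\sqrt{\rho-\nu^2}},\qquad t_y(\nu)=\int_\pi^y\frac{\rho\,dy'}{\sqrt{\rho-\nu^2}} .
\]
It preserves $\alpha$. For $\nu<1$, a complete turn is the twist map
\[
\mathcal T(x,t,\nu)=(x+X(\nu),t+L(\nu),\nu),\qquad X=x_{2\pi}-x_0,\quad L=t_{2\pi}-t_0 .
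\]
Since $\rho-1=\eta\sin^4(y/2)$, as $\nu\to1^-$ we have
\begin{equation}\label{twist}
X\leq L\asymp X\asymp(1-\nu)^{-1/4},\qquad X'\asymp(1-\nu)^{-5/4},\qquad L'=\nu X' .
\end{equation}
Moreover the derivatives of order $j\geq1$ of $\Phi_y^{\pm1}$ with respect to $(y,x,t,\nu)$ are $O((1-\nu)^{-j-1})$, for $y\in[0,2\pi]$.

We now choose $\chi$. Fix a real even function $\beta\in C_c^\infty(\R)$ whose Fourier transform is everywhere positive. For instance take $\beta=e^{-s^2}(\beta_0*\beta_0)$, with $0\neq\beta_0\in C_c^\infty(\R)$ real and even. The map $y\mapsto t_y(1)$ is a diffeomorphism from $(0,2\pi)$ onto $\R$. Therefore
\begin{equation}\label{chi}
\chi(x,y)=-2\cos\big(x-x_y(1)\big)\,\beta\big(t_y(1)\big),\qquad0<y<2\pi,
\end{equation}
defines a smooth function on $\T^2$. It vanishes near $y=0$ and does not depend on $m$.

For $y\in[0,2\pi]$ write a ray as $(x,t,\nu)=\Phi_y(p(y))$. Since $\Phi_y$ preserves $\alpha$, the pair $(p,\ell)$ solves \eqref{contact} with the Hamiltonian $(S-S_0)\circ\Phi_y$. By \eqref{duff} this Hamiltonian is $a^{12}$ times a smooth function of $(y,x,\vartheta,\nu,a)$, where $\vartheta=\omega(a)t$. It is smooth also at $\nu=1$, because $\rho>1$ on the support of $\chi$.

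Hence the map $\mathcal K:p(0)\mapsto p(2\pi)$ and the gain $\mathfrak g=\ell(2\pi)-\ell(0)$ have the form
\[
\mathcal K(p)=p+a^{12}(k_1,k_2,k_3),\qquad\mathfrak g=a^{12}k_4,
\]
where the $k_i(x,\vartheta,\nu,a)$ are smooth near $\nu=1$, $a=0$. In the coordinates $p$ the return map is $\mathcal P=\mathcal T\circ\mathcal K$. It satisfies $\mathcal P^*\alpha=e^{-\mathfrak g}\alpha$ and commutes with the translations of the lattice $2\pi\Z\times(2\pi/\omega(a))\Z\times\{0\}$.

We have $S-S_0=-\rho\chi u_a^{12}/2S_0+O(a^{24})$ and $\pa_yt_y=\rho/S_0$. By \eqref{chi}, the integral in $y$ of $a^{-12}(S-S_0)\circ\Phi_y$ at $(\nu,a)=(1,0)$ is therefore $G=\cos x\;G_0(\vartheta)$, where
\[
G_0(\vartheta)=\int_\R\beta(s)\cos^{12}(\vartheta+\sqrt m\,s)\,ds=2^{-12}\sum_{|j|\leq6}\binom{12}{6+j}\hat\beta(2j\sqrt m)\cos2j\vartheta .
\]
Writing $\pa_t$ for $\sqrt m\,\pa_\vartheta$, we deduce from \eqref{contact} that
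\begin{equation}\label{k34}
k_3=(\pa_x+\pa_t)G,\qquad k_4=-\pa_tG\qquad\text{at }(\nu,a)=(1,0).
\end{equation}

\subsection{An attracting periodic ray}

\begin{lemma}\label{lem:fix}
For $\e$ small there is $a\in[\e,2\e]$ such that $\mathcal P$ has a fixed point $p_*$ modulo the lattice, with
\[
1-\nu_*\asymp\e^8,\qquad L(\nu_*)\asymp\e^{-2},\qquad\mathfrak g(p_*)\asymp\e^{12}.
\]
The spectral radius of $D\mathcal P(p_*)$ is $e^{-\mathfrak g(p_*)/2}<1$.
\end{lemma}

\begin{proof}
Since $\hat\beta>0$, we have $G_0(0)>0$, $G_0'(0)=0$ and $G_0''(0)<0$. So at $(x,\vartheta)=(0,0)$
\begin{equation}\label{nondeg}
(\pa_x+\pa_t)G=0,\qquad\pa_t(\pa_x+\pa_t)G<0,\qquad(\pa_x+\pa_t)^2G<0 .
\end{equation}
Fix $x_*<0$ small. By the implicit function theorem, \eqref{nondeg} also holds at a nearby point $(x_*,\vartheta_*)$. There $-\pa_tG=\pa_xG=-\sin x_*\,G_0(\vartheta_*)>0$.

\smallskip
\noindent{\bf Existence.} We keep $x=x_*$. By \eqref{k34} and \eqref{nondeg}, the equation $k_3=0$ has a smooth solution $\vartheta=\vartheta(\nu,a)$ near $(\nu,a)=(1,0)$, with $\vartheta(1,0)=\vartheta_*$. Along it $k_4\asymp1$.

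Let $j$ be the least integer larger than $2\sqrt m\,\e^{-2}$, and let $a\in[\e,2\e]$. By \eqref{twist}, the equation
\[
X(\nu)+a^{12}k_1(x_*,\vartheta(\nu,a),\nu,a)=2\pi j
\]
has a unique solution $\nu=\nu(a)$ near $1$. It is continuous in $a$, and $1-\nu(a)\asymp\e^8$. Since $L'=\nu X'$, the corresponding return time is
\[
L(\nu(a))+a^{12}k_2=L_j+O(\e^{12}),\qquad L_j:=L\big(X^{-1}(2\pi j)\big)\geq2\pi j .
\]
By \eqref{duff}, $\omega(2\e)-\omega(\e)\geq\e^2/\sqrt m$. Hence the product of $\omega(a)$ and the return time varies by more than $2\pi$ when $a$ runs over $[\e,2\e]$. For some $a$ it belongs to $2\pi\Z$, and this gives $p_*$.

\smallskip
\noindent{\bf Stability.} Let $J=D\mathcal P(p_*)$ and $\mathfrak g_*=\mathfrak g(p_*)$. The relation $\mathcal P^*\alpha=e^{-\mathfrak g}\alpha$ shows that $J$ preserves $\ker\alpha$ and acts on the quotient as $e^{-\mathfrak g_*}$. Its exterior derivative shows that the restriction of $J$ to $\ker\alpha$ has determinant $e^{-\mathfrak g_*}$.

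We have $D\mathcal T={\rm Id}+X'\,(\pa_x+\nu\pa_t)\otimes d\nu$. Therefore
\[
{\rm tr}\,J=3+O(a^{12})+a^{12}X'(\nu_*)\,(\pa_x+\nu_*\pa_t)k_3 .
\]
By \eqref{k34} and \eqref{nondeg}, the last factor tends to a negative limit as $\e\to0$. By \eqref{twist}, $a^{12}X'(\nu_*)\asymp\e^2$. So the trace of $J$ on $\ker\alpha$ is $2-\mathfrak d$, with $\mathfrak d\asymp\e^2$. It lies between $0$ and $2e^{-\mathfrak g_*/2}=2-O(\e^{12})$. The two remaining eigenvalues are thus complex conjugate, with modulus $e^{-\mathfrak g_*/2}$.
\end{proof}

\subsection{The escape function}
Let $r_1=e^{-\mathfrak g_*/2}$ and $r_2=(1+r_1)/2$. We have $\|J\|\lesssim\e^{-10}$. Putting the $3\times3$ matrix $J$ in triangular form by a unitary change of basis, we get $\|J^k\|\lesssim(1+k\|J\|)^2r_1^k$. Hence the quadratic form $q(v)=\sum_{k\geq0}r_2^{-2k}|J^kv|^2$ satisfies
\[
|v|^2\leq q(v)\leq\e^{-N_1}|v|^2,\qquad q(Jv)\leq r_2^2\,q(v).
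\]
The second derivatives of $\mathcal P$ are bounded by a fixed power of $1/\e$ for $|\nu-\nu_*|\leq\frac34(1-\nu_*)$, and $1-r_2\asymp\e^{12}$. So there is $N_2\geq12$ such that, taking differences modulo the lattice,
\begin{equation}\label{trap}
q(p-p_*)\leq\e^{2N_2}\quad\Longrightarrow\quad q(\mathcal Pp-p_*)\leq q(p-p_*),\quad\mathfrak g(p)\geq\mathfrak g_*/2 .
\end{equation}
In this set the coordinate $t$ increases by $O(\e^{-2})$ at each return. Let $\kappa=c\,\e^{14}$, with $c$ so small that $\kappa$ times this increment is at most $\mathfrak g_*/2$.

Let $\Theta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. For $p=(x,t,\nu)$, with $t\in\R$, define
\[
B(p,\ell)=\Big(1-\Theta\big(\e^{-2N_2}q(p-p_*)\big)\Big)\,\Theta\big(\ell-\kappa t-\log\lambda_0-2\big).
\]
By \eqref{trap} and the choice of $\kappa$,
\begin{equation}\label{Bmono}
B\big(\mathcal Pp,\ell+\mathfrak g(p)\big)\geq B(p,\ell).
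\end{equation}

Consider a point of $\R\times T^*\T^2$ with $y\in[0,2\pi]$, $\zeta>0$ and $|\nu-\nu_*|<\frac12(1-\nu_*)$. During one turn $\nu$ varies by $O(\e^{12})$, which is much smaller than $1-\nu_*$. So the ray through this point is described by \eqref{contact} for all $y\in[0,2\pi]$. Let $(p_-,\ell_-)=(p(0),\ell(0))$ and $(p_+,\ell_+)=(\mathcal Pp_-,\ell_-+\mathfrak g(p_-))$, and set
\[
b=\big(1-\Theta(y/\pi)\big)B(p_-,\ell_-)+\Theta(y/\pi)B(p_+,\ell_+).
\]

Since $(p_+,\ell_+)$ is the pair $(p_-,\ell_-)$ of the next turn, $b$ is smooth across $y=0$. It vanishes unless $|\nu-\nu_*|\lesssim\e^{12}$, so it extends smoothly by zero. We have $0\leq b\leq1$. The pairs $(p_\pm,\ell_\pm)$ are constant along the ray during the turn, and $\dot y>0$. Hence \eqref{Bmono} gives $\mathrm Db\geq0$.

On the support of $b$, the time coordinates of $p_\pm$ differ from $t$ by $O(\e^{-2})$, and $\ell_\pm=\log|(\xi,\zeta)|+O(\e^{12})$. Therefore $b=0$ for $|(\xi,\zeta)|\leq\lambda_0e^{\kappa t}$. For the same reason, $b=1$ at time $0$ at the point of the periodic ray with $h=e^4\lambda_0$.

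Finally, $\nu$ and $\ell-\log|(\xi,\zeta)|$ are homogeneous of degree zero, with bounded derivatives. The maps giving $(p_\pm,\ell_\pm)$ are compositions of $\Phi_y^{\pm1}$ and of flows with bounded derivatives. Thus each $S^0$ semi-norm of $b$ and $\pa_tb$ is bounded by a fixed power of $1/\e$, uniformly in $t$ and $\lambda_0$. This proves Proposition \ref{prop:sink}. \qed

\section{Rays near a homoclinic geodesic}\label{sec:homo}
In this section we prove Proposition \ref{prop:homo}. Let $c_0(t)$ be the closed orbit in (H), $L$ its period, and $c(t)$ the homoclinic orbit.

\subsection{The choice of the eigenfunction}
For a smooth real function $e$ let
\[
V_e(t)=v_e(c(t+L))-v_e(c(t)).
\]
This function decays exponentially as $|t|\to\infty$. By (H) there is a function $e$, supported near $x_*$ and away from the closed geodesic, with $v_e(x_*,\xi_*)\neq0$. Then $v_e\circ c$ is compactly supported and not zero, so $V_e\not\equiv0$. The map $e\mapsto V_e(t)$ is linear and continuous on $C^1(M)$, and the eigenfunctions span a dense subspace of $C^1(M)$. Hence $V_e\not\equiv0$ for some real eigenfunction $e$. We fix it and write $v=v_e$.

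The function $\widehat V(\omega)=\int V_e(t)e^{\ii\omega t}dt$ is analytic and not identically zero. So, for all but countably many $m$,
\[
\widehat V(\omega)\neq0,\qquad\omega L\notin2\pi\mathbb Q .
\]

Let $\Sigma\subset S^*M$ be a local section at $c_0(0)$. Take coordinates $z=(z^u,z^s)$ on $\Sigma$ in which the local invariant manifolds are the axes, with norms adapted to the hyperbolic splitting. For a piece of orbit which crosses $\Sigma$ at its initial and final times $t_1,t_2$, define the \emph{reduced integral}
\[
I=\int_{t_1}^{t_2}v\,e^{\ii\omega t}dt-\mathfrak w\,\big(e^{\ii\omega t_2}-e^{\ii\omega t_1}\big),\qquad
\mathfrak w=\frac1{e^{\ii\omega L}-1}\int_0^Lv(c_0(t))e^{\ii\omega t}dt .
\]
It is additive, and it is multiplied by $e^{\ii\omega t'}$ if the orbit is delayed by $t'$. For one turn near $c_0$, starting at $z$, it is $O(|z|)$.

Consequently, the reduced integral of $c$ between two crossing times $s_-<s_+$ has a limit $\mathfrak I$ as $s_\pm\to\pm\infty$. Comparing the integrals over $[s_-,s_+]$ and over $[s_-+L,s_++L]$, we find
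\[
\widehat V(\omega)=(e^{-\ii\omega L}-1)\,\mathfrak I .
\]
Hence $\mathfrak I\neq0$.

\subsection{One excursion of the geodesic flow}
Let $P_0$ be the return map near $c_0$. Let $r>0$ be small and $B_r=\{|z^u|\leq r,\ |z^s|\leq r\}$. The constants in $O(r)$ below do not depend on $r$. By hyperbolicity, if $z,P_0z,\dots,P_0^kz\in B_{3r}$, then $\sum_j|P_0^jz|=O(r)$. So these $k$ turns take a time $kL+O(r)$ and have reduced integral $O(r)$.

Choose two crossings $c(s_-)$ and $c(s_+)$ in the interior of $B_r$, on the unstable and on the stable axis respectively. Take them so far on the tails that the reduced integral between them is $\mathfrak I+O(r)$. Let $P_1$ be the transition map along this piece of $c$.

By transversality and the inclination lemma \cite{KH}, there are an arbitrarily small disc $D_0$ around $c(s_-)$ in the unstable axis and an integer $l$ with the following properties. The sets $P_0^jP_1(D_0)$, $j\leq l$, lie in $B_{2r}$. The map $P_2=P_0^lP_1$ sends $D_0$ diffeomorphically onto a graph $z^s=Z(z^u)$ over $|z^u|\leq2r$, with $|Z|<r/2$ and $|DZ|<1/2$. If $D_0$ is small enough, an orbit which starts near $D_0$ at the time $t$ and performs $P_2$ has reduced integral
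\begin{equation}\label{exc}
e^{\ii\omega(t-s_-)}\mathfrak I+O(r).
\end{equation}

We now keep track of the crossing time, so that all these maps act on $\Sigma\times\R$. We call \emph{good disc} a $C^1$ graph
\[
D=\big\{\big(z^u,Z(z^u),\mathtt t(z^u)\big):|z^u|\leq r\big\},\qquad|Z|\leq r,\quad|DZ|\leq1,\quad|D\mathtt t|\leq C_0,
\]
where $C_0$ will be chosen below. Let $D_k\subset D$ consist of the points whose first $k$ iterates under $P_0$ stay in $B_r$. We use the standard properties of the graph transform, which hold uniformly in $D$, with some $\varrho_1<1$:
\begin{itemize}
\item $P_0^k(D_k)$ is a graph over $|z^u|\leq r$, and its projection on $\Sigma$ tends in $C^1$ to the unstable axis as $k\to\infty$;
\item on this graph, the $z$-component of $P_0^{-j}$, $j\leq k$, has derivative $O(\varrho_1^j)$.
\end{itemize}
Summing the return times, we see that the time coordinate on $P_0^k(D_k)$ has gradient $O(1+C_0\varrho_1^k)$. Thus, for $k$ large, $P_2P_0^k(D_k)$ contains a graph over $|z^u|\leq3r/2$ with
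\begin{equation}\label{strict}
|Z|\leq3r/4,\qquad|DZ|\leq3/4,\qquad|D\mathtt t|\leq C_1(1+C_0\varrho_1^k).
\end{equation}
Here $C_1$ depends neither on $k$ nor on $C_0$. We take $C_0=4C_1$. We then fix $k_0$ so large that \eqref{strict} and $C_0\varrho_1^k\leq1$ hold for $k\geq k_0$. In particular $|D\mathtt t|\leq C_0/2$ in \eqref{strict}.

On $D_k$ we have $\mathtt t=\mathtt t(0)+O(r)$. So the excursion starts at the time $\mathtt t(0)+kL+O(r)$. Since $\omega L/2\pi$ is irrational, there is $k_1$ such that the numbers $e^{\ii\omega kL}$, $k_0\leq k\leq k_1$, are $r$-dense in the unit circle. By \eqref{exc}, for every good disc we can choose $k\in[k_0,k_1]$ so that the orbits just described have reduced integral $-\ii|\mathfrak I|+O(r)$. We fix $r$ so small that this implies
\begin{equation}\label{gain}
-\Im I\geq|\mathfrak I|/2 .
\end{equation}

\subsection{The perturbed flow}
Let $h$ satisfy \eqref{hexp}. The rays project on the orbits of a time dependent vector field on $S^*M$, which is $O(\e)$-close in $C^1$ to the geodesic one. Only the finitely many maps $P_2P_0^k$, $k_0\leq k\leq k_1$, are involved above, and their transition times are bounded by some $T_0$. Their analogues for the rays are $O(\e)$-close to them in $C^1$, uniformly in the initial time. The inequalities \eqref{strict} leave a margin. Hence, for $\e$ small, every good disc contains a compact set which the rays map onto a good disc in a time at most $2T_0$.

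Along a ray,
\[
\frac d{dt}\log h=\frac{\pa_th}h=-\e\omega v\sin\omega t+O(\e^2).
\]
During each step the ray stays $O(\e)$-close to the geodesic with the same starting point. By \eqref{gain}, the quantity
\[
\log h+\e\omega\,\Im(\mathfrak w\,e^{\ii\omega t})
\]
therefore increases at each step by $-\e\omega\,\Im I+O(\e^2)\geq\e\omega|\mathfrak I|/4$.

Start from the disc $Z=0$, $\mathtt t=0$ and iterate. A point in the intersection of the resulting nested compact sets gives a ray which performs at least $\tau/(2T_0\e)-1$ complete steps before the time $\tau/\e$. Along it $\log h$ increases by at least $\gamma\tau-O(\e)$, where $\gamma=\omega|\mathfrak I|/(8T_0)$. Since $h=|\xi|(1+O(\e))$, Proposition \ref{prop:homo} follows. \qed

\end{document}
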